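\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\dom}{dom}
\newcommand{\cat}{{}^\smallfrown}
\newcommand{\rest}{{\upharpoonright}}

\title{The triangle-free subgraph problem\\ of Erd\H{o}s and Hajnal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
P.~Erd\H{o}s and A.~Hajnal conjectured that a graph of infinite chromatic number $\mu$ always has a triangle-free subgraph of chromatic number $\mu$. P.~Komj\'ath and S.~Shelah forced a counterexample for $\mu=\aleph_1$. We refute the conjecture in ZFC, for every infinite successor cardinal $\mu$.
\end{abstract}

Erd\H{o}s and Hajnal studied how far a graph can be thinned out without lowering its chromatic number. The notions involved are these:

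\begin{definition}
Let $G$ be a graph and $\kappa$ a cardinal.
\begin{itemize}
\item[(i)] $G$ is \emph{$\kappa$-colorable} if it has a proper coloring with $\kappa$ colors, that is, one in which adjacent vertices get different colors. The least such $\kappa$ is the \emph{chromatic number} of $G$.
\item[(ii)] A \emph{clique} is a set of pairwise adjacent vertices, and $G$ is \emph{triangle-free} if it has no clique of size $3$.
\end{itemize}
Subgraphs need not be induced. The size of a graph is the number of its vertices.
\end{definition}

For every infinite $\mu$, Erd\H{o}s and Rado \cite{ER} constructed a triangle-free graph of size and chromatic number $\mu$. So the complete graph on $\mu$ vertices can be made triangle-free without loss of chromatic number. Erd\H{o}s and Hajnal conjectured that the same is true of every graph:

\medskip

\noindent{\bf Problem: P. Erd\H{o}s and A. Hajnal} (see \cite{KS})
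{\it Let $\mu$ be an infinite cardinal. Does every graph of chromatic number $\mu$ contain a triangle-free subgraph of chromatic number $\mu$?}

\medskip

R\"odl \cite{Ro} proved that the answer is positive for $\mu=\aleph_0$. The companion conjecture on finite subgraphs of large girth has recently been disproved (see \cite{NW}), but by R\"odl's theorem no counterexample of that kind can work for triangles. For $\mu=\aleph_1$, Komj\'ath and Shelah \cite{KS} obtained a negative answer in a forcing extension. They expected the conjecture to be false already in ZFC, but were unable to show it. As far as we know, this has remained open for every uncountable $\mu$. The following theorem confirms their expectation.

\begin{theorem}\label{main}
For every infinite cardinal $\kappa$ there is a graph $G$ of size $2^\kappa$ and chromatic number $\kappa^+$ such that every subgraph of $G$ without an infinite clique is $\kappa$-colorable. More generally, if $\lambda$ is infinite and $\kappa^{<\lambda}=\kappa$, then every subgraph of $G$ without a clique of size $\lambda$ is $\kappa$-colorable.
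\end{theorem}

Thus the conjecture fails at every infinite successor cardinal, and it still fails there if the triangle is replaced by any countable graph. The Continuum Hypothesis is enough for a counterexample of size $\aleph_1$. In Theorem~\ref{sharp} we show that ZFC cannot provide a counterexample of size at most $2^{\aleph_0}$ without infinite cliques.

Our proof of Claim~\ref{lower} is modeled on an argument in Th\"ummel's solution \cite{Th} of the problem of Horn and Tarski. He works on a tree of transfinite sequences. To defeat a given decomposition, he climbs the tree, collects witnesses for every piece, and forms one more element which conflicts with all of them. To obtain a decomposition of a weaker kind, he sorts the elements by finitely many parameters. The proof of Claim~\ref{upper} resembles this second step, for one subgraph at a time.

The graph itself is not new in spirit. For $\kappa=\omega$, its restriction to the injective sequences with co-infinite range is the graph of Bowler and Pitz \cite{BP}. They used it to simplify D.~Soukup's construction \cite{So} of an uncountably chromatic graph with no uncountable infinitely connected subgraph. The new point is Claim~\ref{upper} below, which applies to their graph as well. Allowing arbitrary sequences shortens the proof of Claim~\ref{lower} and makes it work for all $\kappa$.

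\begin{definition}
Fix an infinite cardinal $\kappa$ and let $T=\bigcup_{\alpha<\kappa^+}{}^{\alpha}\kappa$, ordered by inclusion. Let $t\in T$ and $i<\kappa$. There is at most one $\beta\in\dom t$ such that
$$t(\beta)=i\qquad\text{and}\qquad t(\gamma)>i\ \text{ for all }\gamma\in\dom t\text{ with }\gamma>\beta.$$
If there is one, we put $t[i]=t\rest\beta$. Otherwise $t[i]$ is undefined. The graph $G$ has vertex set $T$, and its edges are the pairs $\{t[i],t\}$ for which $t[i]$ is defined.
\end{definition}

We have $|T|=2^\kappa$. Every edge joins a sequence to one of its proper initial segments. For a fixed $t$, different $i$ give different vertices $t[i]$. We need one more property:
\begin{equation}\label{coh}
\text{if $s=t[i]$, $j<i$ and $s[j]$ is defined, then $t[j]=s[j]$.}\tag{$*$}
\end{equation}
Indeed, let $s[j]=s\rest\beta$. Then $t(\beta)=s(\beta)=j$, the later entries of $s$ are greater than $j$, and the entries of $t$ outside $\dom s$ are at least $i>j$. Hence $t[j]=t\rest\beta$.

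Theorem~\ref{main} follows from the next two claims.

\begin{claim}\label{lower}
The chromatic number of $G$ is $\kappa^+$.
\end{claim}

\begin{proof}
Coloring each sequence by its length shows that $\kappa^+$ colors suffice. Now let $c:T\to\kappa$ be arbitrary. We will find an edge on which $c$ is constant.

For $s\in T$ and $i<\kappa$ let
$$C_i(s)=\{t\in T\ :\ t\supseteq s\text{ and }t(\gamma)\geq i\text{ for all }\gamma\in\dom t\setminus\dom s\}.$$
We define a $\subseteq$-increasing sequence $\{s_i\}_{i\leq\kappa}$ in $T$. Start with $s_0=\emptyset$ and take unions at limit steps. These unions lie in $T$ because $\kappa^+$ is regular. Suppose that $s_i$ is given, where $i<\kappa$. If $C_i(s_i)$ contains a vertex of color $i$, choose such a vertex $t_i$ and put $s_{i+1}=t_i\cat i$. Otherwise put $s_{i+1}=s_i$. In both cases all entries added at step $i$ are at least $i$.

Let $t=s_\kappa$ and $i=c(t)$. The entries of $t$ outside $\dom s_i$ were added at steps $j\geq i$, so $t\in C_i(s_i)$. Therefore $C_i(s_i)$ does contain a vertex of color $i$, and $t_i$ was chosen. Now $t\supseteq t_i\cat i$, and all further entries of $t$ were added at steps $j>i$. This means that $t[i]=t_i$. So $t_i$ and $t$ are adjacent and both have color $i$.
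\end{proof}

\begin{claim}\label{upper}
Let $\lambda$ be an infinite cardinal with $\kappa^{<\lambda}=\kappa$. Then every subgraph $H$ of $G$ without a clique of size $\lambda$ is $\kappa$-colorable.
\end{claim}

\begin{proof}
Note that $\lambda\leq\kappa$, and that $\lambda=\omega$ is always allowed. We may assume that the vertex set of $H$ is $T$. For $t\in T$ define $Q(t)\subseteq\kappa$ by recursion on $i<\kappa$. We put $i$ into $Q(t)$ if and only if
\begin{itemize}
\item[(a)] $t[i]$ is defined and is adjacent to $t$ in $H$, and
\item[(b)] $t[i]$ is adjacent to $t[j]$ in $H$ for every $j\in Q(t)\cap i$.
\end{itemize}
The vertices $t[i]$, $i\in Q(t)$, form a clique of $H$, so $|Q(t)|<\lambda$. Hence $T$ is the union of the sets
$$T_Q=\{t\in T\ :\ Q(t)=Q\},\qquad Q\in[\kappa]^{<\lambda},$$
and there are only $\kappa$ of these. It is enough to show that $H$ is $\kappa$-colorable on each $T_Q$.

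Suppose that $s,t\in T_Q$ are adjacent in $H$, say $s=t[i]$. We show that $i\in Q$. Condition (a) holds for $t$ and $i$ by assumption. To check (b), let $j\in Q(t)\cap i$. Since $Q(t)=Q(s)$, condition (a) for $s$ and $j$ says that $s[j]$ is defined and is adjacent to $s$ in $H$. By (\ref{coh}) we have $s[j]=t[j]$. Thus $t[j]$ is adjacent to $s=t[i]$ in $H$. This proves (b), and so $i\in Q(t)=Q$.

It follows that each $t\in T_Q$ is adjacent in $H$ to at most $|Q|<\kappa$ of its initial segments in $T_Q$. By recursion on the length of $t\in T_Q$, give $t$ the least color below $\kappa$ not used on these initial segments. The resulting coloring is proper for $H$ on $T_Q$.
\end{proof}

The graph $G$ has infinite cliques, and it is natural to look for an example without them. We show that in the constructible universe there is none of the same size when $\kappa$ is regular.

Recall that Jensen's principle $\diamondsuit^*(\kappa^+)$ asserts the existence of families $\mathcal D_\delta$, $\delta<\kappa^+$, each consisting of at most $\kappa$ subsets of $\delta$, with the following property: for every $X\subseteq\kappa^+$ there is a club $C\subseteq\kappa^+$ such that $X\cap\delta\in\mathcal D_\delta$ for all $\delta\in C$. If $V=L$, then this principle and $2^\kappa=\kappa^+$ hold for every infinite $\kappa$, and $\kappa^{<\kappa}=\kappa$ holds for every regular $\kappa$ (see \cite{De}). The use of diamond sequences to guess colorings of graphs goes back to Hajnal and M\'at\'e \cite{HM}.

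\begin{theorem}\label{sharp}
Let $\kappa$ be infinite, and assume $\kappa^{<\kappa}=\kappa$ and $\diamondsuit^*(\kappa^+)$. Then every graph of size and chromatic number $\kappa^+$ without an infinite clique has a triangle-free subgraph of chromatic number $\kappa^+$.
\end{theorem}

Let $\Gamma$ be a graph on $\kappa^+$ which has no infinite clique and whose triangle-free subgraphs are all $\kappa$-colorable. We have to prove that $\Gamma$ is $\kappa$-colorable. From now on all subgraphs have vertex set $\kappa^+$, and adjacency refers to $\Gamma$. For a subgraph $A$ and $v<\kappa^+$, let $A(v)$ be the set of all $u<v$ such that $\{u,v\}$ is an edge of $A$. Conversely, any choice of sets $A(v)\subseteq\Gamma(v)$ determines a subgraph $A$.

\begin{claim}\label{guess}
For every subgraph $A$ of $\Gamma$ there are sets $F(v)\subseteq A(v)$ of size less than $\kappa$, $v<\kappa^+$, such that the subgraph $B$ given by
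$$B(v)=\{u\in A(v)\ :\ u\text{ is adjacent to no element of }F(v)\}$$
is $\kappa$-colorable.
\end{claim}

\begin{proof}
For each $v<\kappa^+$ enumerate $\{\emptyset\}\cup\bigcup_{\delta\leq v}\mathcal D_\delta$ as $\{X_{v,\xi}\}_{\xi<\kappa}$, with repetitions allowed. We build a set $H(v)\subseteq A(v)$ in $\kappa$ steps. At step $\xi$, if some element of $A(v)\cap X_{v,\xi}$ is adjacent to none of the vertices chosen for $v$ at earlier steps, we choose one such element. It may have been chosen before. Let $H(v)$ be the set of all vertices chosen for $v$.

No two elements of $H(v)$ are adjacent, so $v$ is not the largest vertex of a triangle of $H$. Hence $H$ is triangle-free, and it has a proper coloring $c:\kappa^+\to\kappa$.

Intersecting $\kappa$ clubs, we find a club $C$ such that $c^{-1}\{i\}\cap\delta\in\mathcal D_\delta$ for all $i<\kappa$ and $\delta\in C$. Let $\delta(v)$ be the largest element of $C\cup\{0\}$ which is at most $v$. The fibers of the map $v\mapsto\delta(v)$ are bounded intervals of $\kappa^+$, so there is a function $e:\kappa^+\to\kappa$ which is injective on each of them. For every $v$ fix $\xi(v)<\kappa$ with
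$$X_{v,\xi(v)}=\{u<\delta(v)\ :\ c(u)=c(v)\},$$
and let $F(v)$ be the set of vertices chosen for $v$ before step $\xi(v)$. Then $|F(v)|<\kappa$.

No vertex was chosen for $v$ at step $\xi(v)$, since it would be an element of $H(v)$ of color $c(v)$. Therefore $B(v)\cap X_{v,\xi(v)}=\emptyset$. So if $u\in B(v)$ and $c(u)=c(v)$, then $\delta(v)\leq u<v$. In that case $\delta(u)=\delta(v)$, and hence $e(u)\neq e(v)$. Thus $v\mapsto(c(v),e(v))$ is a proper coloring of $B$.
\end{proof}

\begin{claim}
$\Gamma$ is $\kappa$-colorable.
\end{claim}

\begin{proof}
We define subgraphs $A_\sigma$ for $\sigma\in{}^{<\omega}\kappa$, starting with $A_\emptyset=\Gamma$. Given $A_\sigma$, Claim~\ref{guess} provides sets $F_\sigma(v)$, a subgraph $B_\sigma$, and a proper coloring $c_\sigma:\kappa^+\to\kappa$ of $B_\sigma$. Write $F_\sigma(v)=\{w_{\sigma\cat i}(v)\}_{i<k_\sigma(v)}$ with $k_\sigma(v)<\kappa$. For $i<k_\sigma(v)$ put
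$$A_{\sigma\cat i}(v)=\{u\in A_\sigma(v)\ :\ u\text{ is adjacent to }w_{\sigma\cat i}(v)\},$$
and for $i\geq k_\sigma(v)$ put $A_{\sigma\cat i}(v)=\emptyset$. Then
\begin{equation}\label{split}
A_\sigma(v)=B_\sigma(v)\cup\bigcup_{i<\kappa}A_{\sigma\cat i}(v).\tag{$**$}
\end{equation}

For each $v$ the set $S(v)=\{\sigma : A_\sigma(v)\neq\emptyset\}$ is closed under initial segments. It has no infinite branch. To see this, suppose that $b\in{}^\omega\kappa$ is one, and let $w_n=w_{b\rest(n+1)}(v)$. For $m<n$ we have
$$w_n\in A_{b\rest n}(v)\subseteq A_{b\rest(m+1)}(v),$$
so $w_n$ is adjacent to $w_m$. Then $\{w_n\}_{n<\omega}$ is an infinite clique of $\Gamma$, contrary to our assumption.

Every node of $S(v)$ has fewer than $\kappa$ immediate successors in $S(v)$. The cardinal $\kappa$ is regular because $\kappa^{<\kappa}=\kappa$, so all levels of $S(v)$ have size less than $\kappa$. Hence $|S(v)|<\kappa$: by K\"onig's lemma if $\kappa=\omega$, and by regularity otherwise.

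Color $v$ by the function with domain $S(v)$ which sends $\sigma$ to $c_\sigma(v)$. At most $\kappa^{<\kappa}=\kappa$ colors are used. Let $u\in\Gamma(v)=A_\emptyset(v)$. Since $S(v)$ has no infinite branch, finitely many applications of (\ref{split}) lead to some $\sigma\in S(v)$ with $u\in B_\sigma(v)$. For this $\sigma$ we have $c_\sigma(u)\neq c_\sigma(v)$. So either $S(u)\neq S(v)$, or the colors of $u$ and $v$ differ at $\sigma$. The coloring is therefore proper, and Theorem~\ref{sharp} is proved.
\end{proof}

Two questions are not settled here. We do not decide the problem of Erd\H{o}s and Hajnal for uncountable limit cardinals $\mu$, and we do not know whether ZFC alone gives a counterexample of size $\aleph_1$.

\end{document}
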